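\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\prev}{prev}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\data}{data}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\run}{run}
\DeclareMathOperator{\DTIME}{DTIME}
\newcommand{\bits}{\{0,1\}}
\newcommand{\easy}{\mathrm{Easy}}
\renewcommand{\mid}{\,|\,}

\begin{document}

\title{The time hierarchy for Kolmogorov complexity needs no exponential gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Programs of length at most $k$ print strictly more $n$-bit strings if their time bound $t$ is multiplied by roughly~$2^k$.
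  Whether this exponential factor is needed is a question that goes back to Longpr\'e's hierarchy theorems from 1986.
  We show that a factor polynomial in $n$ and $\log t$ suffices, for all $k$ from $O(\log n + \log\log t)$ up to~$n-3$.
  Moreover, with an additional factor $2^d$, some new string has a program of length at most~$k-d$.
  For length conditional complexity, constructible bounds and $k \le 0.99n$, time $O(kt\log t)$ already gives $\Omega(2^k)$ new strings.

  We also obtain a deterministic time hierarchy for machines with long advice:
  for all positive integers $b$ and $c$, the class $\mathrm P/n^b$ is not contained in $\DTIME(n^c)/n^b$.
  All results are unconditional.
\end{abstract}

\section{Introduction}

The time-bounded Kolmogorov complexity $\C^t(x)$ is the minimal length of a program that prints the string $x$ in at most $t$ steps.
Programs are run on a fixed universal Turing machine $U$ that simulates other machines with logarithmic slowdown.
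The conditional version $\C^t(x \mid y)$ is defined by giving $y$ to the program as an input.
Appendix~\ref{sec:machines} contains our conventions, and~\cite[chapter~7]{LV} contains more background.

Hartmanis~\cite{Hartmanis} proposed to classify strings by the length and the running time of their programs.

\begin{definition*}
  $\easy_n(k,t) \;=\; \{ x \in \bits^n : \C^t(x) \le k \}$.
\end{definition*}

\noindent
These sets grow with~$t$. How much time must be added before they grow strictly?
For classes of languages, the time hierarchy theorem says that little more than a logarithmic factor is enough.
For strings, diagonalization is far more expensive.
The first string outside $\easy_n(k,t)$ has a short description, but to find it, we run all programs of length at most~$k$, and this takes about $2^k t$ steps.
A gap of this size appears in the time hierarchy of Longpr\'e~\cite{Longpre}, see also~\cite[section~7.1]{LV}.
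The problem of reducing it is the subject of Talebanfard's thesis~\cite{Talebanfard}.
Already for $k = n/2$ and $t = n^2$, we know of no earlier unconditional separation with a factor~$2^{o(n)}$.

Our main result is that a polynomial factor suffices.

\begin{theorem}\label{th:main}
  There is a constant $c$ with the following property. Let $n,k,t$ and $d$ be nonnegative integers with $t \ge n \ge 3$ and
  $d + c\log(n\log t) \le k \le n-3$. Then some $n$-bit string $x$ satisfies
  \[
    \C^t(x) \;>\; k \qquad\text{and}\qquad \C^{t'}(x) \;\le\; k-d, \qquad\text{where }\; t' = 2^d \cdot t \cdot (n\log t)^c .
  \]
\end{theorem}

\noindent
For $d=0$ we obtain
\[
  \easy_n(k,t) \;\subsetneq\; \easy_n\big(k,\; t\cdot(n\log t)^c\big).
\]
Some logarithmic lower bound on $k$ is unavoidable, since a program for $x$ also describes~$n$.
The difference $\C^t(x) - \C^{t'}(x)$ is a form of {\em computational depth}~\cite{depth}.
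For polynomial $t$, the theorem makes it exceed any given multiple of $\log n$ while $t'$ remains polynomial, and the drop occurs at a prescribed level~$k$ of complexity.

Part of the factor $(n\log t)^c$ pays for writing $n$, $k$ and the time bound into the program.
If these are known, the gap is smaller.

\begin{definition*}
  A pair of integer functions $k,t$ is {\em admissible} if $1 \le k(n) \le n-3$ and $t(n) \ge n$ for all $n \ge 4$, and both values are computable from $n$ in time~$O(t(n))$.
  Omitting the argument $n$, we write
  \[
    \tau \;=\; k \cdot \Big\lceil \frac{k}{n-k} \Big\rceil \cdot t .
  \]
\end{definition*}

\begin{theorem}\label{th:conditional}
  For each admissible pair there is a constant $c$ such that for all $n \ge 4$ and $0 \le d \le k-c$, some $n$-bit string $x$ satisfies
  \[
    \C^t(x \mid n) \;>\; k \qquad\text{and}\qquad \C^{cT\log T}(x \mid n) \;\le\; k-d, \qquad\text{where }\; T = 2^d\tau .
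  \]
\end{theorem}

\noindent
If $k \le 0.99n$, then $\tau = O(kt)$. Thus for $d=0$, the factor $2^k$ is replaced by~$k$, and the remaining logarithm is the slowdown of~$U$.
Every method that treats the fast programs as a black box needs the factor~$2^d$, see Lemma~\ref{lem:bob}.
We do not know whether the factor $k$ can be removed.

\bigskip
\noindent
How many strings separate the two time bounds?
Daylight, Koolen and Vit\'anyi~\cite{DKV} showed that a constant fraction of the compressible strings is incompressible within a given computable time bound.
In that statement, the short programs may be arbitrarily slow. We show that they can be fast.

\begin{theorem}\label{th:many}
  For each admissible pair and each $\varepsilon > 0$, there are a machine $G$ and a constant $c$ with the following property.
  If $0 \le d \le k - c$ and $n-k \ge c(d+1)$, then $w \mapsto G(w,n)$ is an injection from $\bits^{k-d}$ to $\bits^n$, it is computed in time $2^{c(d+1)}\tau$, and
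  \[
    \Pr_{w \in \bits^{k-d}} \big[\, \C^t(G(w,n) \mid n) > k \,\big] \;\;\ge\;\; 1-\varepsilon .
  \]
\end{theorem}

\noindent
Take $\varepsilon = 1/2$ and let $d$ be the length of a description of~$G$.
If $k$ and $n-k$ exceed a suitable constant, it follows that $\Omega(2^k)$ strings satisfy $\C^{O(\tau\log\tau)}(x \mid n) \le k < \C^t(x \mid n)$.
This number is optimal up to a constant factor.

\bigskip
\noindent
Our last result is about languages.
Let $\DTIME(t)/a$ be the class of languages that are decided in time $O(t(n))$ with an advice string of length at most $a(n)$ for each input length~$n$.
The usual diagonalization spends one input on each advice string, and therefore it stops at about $n$ bits of advice.
Vyas and Williams~\cite{VW} proved a hierarchy of uniform machines against advice that is nearly optimal relative to oracles.
We give advice to both sides, and then its length can be much larger than~$n$.

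\begin{theorem}\label{th:advice}
  Let $a,s,t$ be positive integer functions that are computable in time $O(t(n))$.
  Assume that $s \le a = o(2^n)$, that $t \ge n + a$, and that $s$ tends to infinity.
  There is a language in
  \[
    \DTIME\big(8^s\, a^2\, t\log t\big)\big/(a-s)
  \]
  on which each machine with running time $O(t)$ and at most $a$ bits of advice errs at all large input lengths.
\end{theorem}

\noindent
For example, $\DTIME(n^5)/n^2 \subsetneq \DTIME(n^{10})/n^2$.
In general, $\mathrm P/n^b \not\subseteq \DTIME(n^c)/n^b$ for all positive integers $b$ and~$c$.

\medskip
We prove the theorems with games in which the opponent controls the outputs of the fast programs; see~\cite{games} for other uses of games in Kolmogorov complexity.
Our games are variants of the {\em range avoidance} or {\em missing string} problem~\cite{Korten,VW}, and the strategy builds on work about that problem.
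We unfold a length-increasing function into a binary tree, as in~\cite{GGM}, and diagonalize against all such trees.
This is the approach of Paris, Wilkie and Woods~\cite{PWW} to the weak pigeonhole principle, and Korten~\cite{Korten} applied these trees to range avoidance.
Following Chen, Hirahara and Ren~\cite{CHR}, Li~\cite{Li} traversed the trees in post-order and compared two of them by descending along a single path.
Korten and Pitassi~\cite{KP} then reduced range avoidance to finding the extreme element of an efficiently computable linear order.

The objects compared in Li's argument are partial trees, and each is described by a list of many programs.
For a hierarchy theorem this is too long, because each extra bit doubles our running time.
The new ingredient is Proposition~\ref{prop:order}, which provides a suitable order on the {\em programs themselves}.

In sections~\ref{sec:gameG} and~\ref{sec:gameH} we define two games and derive the theorems from the existence of winning strategies.
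The strategies are constructed in sections~\ref{sec:stratG} and~\ref{sec:stratH}.

\section{One separating string, the game}\label{sec:gameG}

{\em Description of game $\mathcal G_{m,n,\ell,Q}$.}
The parameters are integers with $m \ge 1$, $n \ge m+2$, $0 \le \ell \le m$ and $Q \ge 0$.
A board has $2^m$ {\em cells}, which we identify with the $m$-bit strings.
Alice has $2^\ell$ {\em agents}, which we identify with the $\ell$-bit strings.
\begin{itemize}[leftmargin=*]
  \item Alice announces a deterministic algorithm for each agent.
  \item Bob, who knows these algorithms, writes an $n$-bit string $D(q)$ in each cell~$q$.
  \item Each agent inspects at most $Q$ cells, possibly adaptively, and outputs an $n$-bit string. The agents do not communicate.
\end{itemize}
Alice wins if the output of at least one agent does not appear on the board.
A family of strategies for Alice is {\em efficient} if a single Turing machine, on input $m$, $n$ and $w$, executes the algorithm of agent $w$ in $O(Qn)$ steps.
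The time needed to answer the inspections is not counted here.

\medskip
\noindent
{\em Discussion.}
Cells represent the fast programs, and agents represent the slower ones.
Since the slower programs must also contain a description of the strategy, we need $\ell < m$.
Hence Bob has enough room for the outputs of all agents.
His difficulty is that by writing one output on the board, he may change others.
If the agents inspect too few cells, he can avoid this.

\begin{lemma}\label{lem:bob}
  If $Q < 2^{m-\ell}$, then Bob wins the game~$\mathcal G_{m,n,\ell,Q}$.
\end{lemma}

\begin{proof}
  Bob simulates all agents on the board that contains $0^n$ in each cell.
  Together they inspect at most $2^\ell Q \le 2^m - 2^\ell$ cells.
  He writes their outputs in $2^\ell$ of the other cells, and no output changes.
\end{proof}

\noindent
This bound is tight up to a factor polynomial in~$m$. Let
\[
  N(m,n) \;=\; m \cdot \Big\lceil \frac{2m}{n-m-1} \Big\rceil \;\le\; 2m^2 .
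\]

\begin{lemma}\label{lem:stratG}
  Alice has an efficient winning strategy in the games $\mathcal G_{m,n,\ell,Q}$ with $Q = O\big(2^{m-\ell} N(m,n)\big)$.
\end{lemma}

\noindent
The lemma is proven in section~\ref{sec:stratG}.
To apply it, we let the universal machine play for Bob.
Given $k$, $n$, $t$ and a condition~$y$, let $m = k+1$.
The cell $0^i1p$ {\em represents} the program~$p$. Thus each program of length at most $k$ is represented by exactly one cell.
In the {\em board of $U$ for time $t$ and condition $y$}, this cell contains $U(p,y)$, provided that the computation halts within $t$ steps with an output of length~$n$.
All remaining cells contain~$0^n$. We use two properties of this board.
\begin{itemize}[leftmargin=*]
  \item Each $n$-bit string $x$ that is not on the board satisfies $\C^t(x \mid y) > k$.
  \item If $k, |y| \le n \le t$, then a cell can be inspected in $O(t)$ steps, by running the fixed machine $U$ with a counter.
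\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  Let $j = \lceil \log t \rceil$, and let $z$ be a self-delimiting code of $(n,k,j)$ of length $O(\log(n\log t))$.
  Consider the machine $M$ that on input $zw$ decodes $z$, and executes agent $w$ of Lemma~\ref{lem:stratG} on the board of $U$ for time $2^j$ and the empty condition.
  This machine does not depend on the parameters. Let $e$ be the prefix that makes $U$ simulate~$M$, and let
  \[
    \ell \;=\; k - d - |e| - |z| .
  \]
  If the constant $c$ is large enough, then $\ell \ge 0$.
  Since Alice wins, there is a $w \in \bits^\ell$ for which $x = M(zw)$ is not on the board.
  Hence $\C^t(x) \ge \C^{2^j}(x) > k$.

  The string $ezw$ is a program for $x$ of length $k-d$. Since $2^j < 2t$, the running time of $M$ is at most
  \[
    T \;=\; O\big(2^{m-\ell} \cdot n^2 \cdot t\big) \;=\; O\big(2^{d + |z|} \cdot n^2 \cdot t\big) \;\le\; 2^d \cdot t \cdot (n\log t)^{O(1)} .
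  \]
  The simulation by $U$ multiplies this by $O(\log T)$, which is $O(n + \log t)$ because $d < n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:conditional}]
  Now the code $z$ is not needed.
  On input $w$ and condition $n$, the machine $M$ computes $k$ and~$t$, and executes agent $w$ on the board of $U$ for time $t$ and condition~$n$.
  Let $e$ be its prefix, assume $c \ge |e|$, and let $\ell = k-d-|e|$.
  We have $m \le 2k$ and $n-m-1 \ge (n-k)/3$, and hence
  \begin{equation}\tag{*}\label{eq:N}
    N(m,n) \cdot t \;\le\; 24\,\tau .
  \end{equation}
  Thus on inputs of length $\ell$, the machine $M$ runs in time $O(2^d\tau)$.
  For some $w \in \bits^\ell$ its output is not on the board, and $ew$ is the required program.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:advice}]
  Fix an input length $n$. Let $m = a+s+1$, $n_1 = 3m+1$ and $t_1 = s\,t\,\lceil \log t\rceil$.
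  Note that $m = O(a)$ and $N(m,n_1) = m$.
  We assume that $n$ is large enough for $n_1 \le 2^n$; at the finitely many other lengths, the language is empty.
  Let $y_1, \ldots, y_{n_1}$ be the first $n_1$ strings of length~$n$.

  Consider a board with strings of length $n_1$, whose cells represent the programs of length at most~$a+s$.
  In the cell of a program $p$, the $i$-th bit is $1$ if and only if $U(p,y_i)$ outputs $1$ within $t_1$ steps. The cell $0^m$ contains~$0^{n_1}$.
  An inspection takes $O(a\,t_1)$ steps.
  By Lemma~\ref{lem:stratG} with $\ell = a-s$, the output $x$ of some agent $w$ is not on the board.
  The $n$-bit strings of our language $L$ are those $y_i$ for which the $i$-th bit of $x$ is~$1$.

  With advice $w$, we can compute $x$ with $O(4^s a)$ inspections. Hence $L$ is decided in time $O(4^s a^2 t_1) \le O(8^s a^2 t\log t)$.

  Now consider any machine with running time $O(t)$, and let $e$ be its prefix.
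  Since $s$ tends to infinity, for all large $n$ we have $|e| \le s$, and $U$ simulates this machine on $n$-bit inputs within $t_1$ steps.
  If the machine decided $L$ at such a length with an advice string $\alpha$ of length at most $a$, then the cell of $e\alpha$ would contain~$x$.
  But $x$ is not on the board.
\end{proof}

\section{Many separating strings, the game}\label{sec:gameH}

For Theorem~\ref{th:many}, almost all agents must succeed.

\medskip
\noindent
{\em Description of game $\mathcal H_{m,n,\ell,Q,\varepsilon}$.}
The players move as in $\mathcal G_{m,n,\ell,Q}$.
Alice wins if the outputs of the $2^\ell$ agents are pairwise different, and at most $\varepsilon 2^\ell$ of them appear on the board.

\begin{lemma}\label{lem:stratH}
  For each $\varepsilon > 0$ there is a constant $c$ such that Alice has an efficient winning strategy in the games $\mathcal H_{m,n,\ell,Q,\varepsilon}$ with
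  \[
    c \le \ell < m, \qquad n-m \,\ge\, c\,(m-\ell) \qquad\text{and}\qquad Q \,=\, 2^{c(m-\ell)} N(m,n).
  \]
\end{lemma}

\noindent
The lemma is proven in section~\ref{sec:stratH}.

\begin{proof}[Proof of Theorem~\ref{th:many}]
  On input $w$ and condition $n$, the machine $G$ executes agent $w$ of Lemma~\ref{lem:stratH} on the board of $U$ for time $t$ and condition~$n$.
  We have $\ell = k-d$ and $m - \ell = d+1$. Thus the assumptions of the lemma hold if the constant in the theorem is large enough.
  By~\eqref{eq:N}, the running time is $2^{O(d+1)}\tau$.
  The outputs are pairwise different, and all but a fraction $\varepsilon$ of them are not on the board.
\end{proof}

\section{One separating string, winning strategy}\label{sec:stratG}

Both strategies use the following ranking of the cells. In this section, we write $N = N(m,n)$.

\begin{proposition}\label{prop:order}
  Let $m \ge 1$ and $n \ge m+2$. With each board $D \colon \bits^m \rightarrow \bits^n$ one can associate a strict linear order $\prec$ on the cells and a function $\nxt \colon \bits^m \rightarrow \bits^n$ such that:
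  \begin{itemize}
    \item[(a)] the string $\nxt(q)$ starts with $q$,
    \item[(b)] if $D(q') = \nxt(q)$, then $q \prec q'$,
    \item[(c)] a fixed Turing machine computes $\nxt$ and decides $\prec$ with $O(N)$ inspections and $O(Nn)$ further steps.
  \end{itemize}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:stratG}]
  {\em Strategy of agent $w$.}
  Scan the $2^{m-\ell}$ cells that start with $w$, and keep the largest one in the order~$\prec$.
  If this cell is $q$, output $\nxt(q)$.
  {\em End of the strategy.}

  \smallskip
  By (c), the strategy is efficient and makes $O(2^{m-\ell}N)$ inspections.
  Let $q^*$ be the largest cell of the whole board.
  The agent that is a prefix of $q^*$ outputs $\nxt(q^*)$.
  By~(b), a cell containing this string would be larger than~$q^*$. Hence there is no such cell.
\end{proof}

\begin{proof}[Proof idea for Proposition~\ref{prop:order}]
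  Ignore (a) for a moment. We could order the cells by the numbers they contain and let $\nxt(q) = D(q)+1$.
  The only problem is overflow: Bob writes $1^n$ somewhere.
  So we look for counters that Bob can not set to a maximal value.

  We read the content of a cell as a pair of pointers to cells. Then each cell $p$ is the root of a binary tree of depth~$m$, and trees are compared lexicographically.
  There are as many leaf positions as there are cells.
  At position $p$, we declare the label that tree $p$ has there to be the smallest one.
  Thus each tree has a known leaf that can be increased.

  To obtain a tree with a larger leaf, we need new copies of the $m$ nodes above that leaf, as in the path copying method for persistent data structures~\cite{persistent}.
  Alice can not write on the board, but she can output the desired content of a node, and Bob must then store it for her.
  Each request also contains a pointer to the previous one.
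  Thus, whoever finds the request on the board can determine which tree is being updated and how far the update has progressed.
  These two pieces of information determine the rank of the cell.
  If $n$ is close to $m$, then a node does not fit in one cell, and we spread it over several consecutive requests.
\end{proof}

\noindent
For the formal proof, fix a board $D$. Let $g = n-m-1$ and $r = \lceil 2m/g \rceil$, so that $N = mr$.
Split the content of each cell in three parts,
\[
  D(q) \;=\; \prev(q)\;\flag(q)\;\data(q),
\]
of lengths $m$, $1$ and~$g$. Note that $\prev(q)$ is a cell. The {\em record} of $q$ is the concatenation
\[
  \rec(q) \;=\; \data(\prev^{r-1}(q)) \;\cdots\; \data(\prev(q)) \;\data(q).
\]
Its length is $rg \ge 2m$. Let $q[0]$ be the first $m$ bits of the record, and let $q[1]$ be the next $m$ bits.
These two cells are the {\em children} of~$q$.
We extend the notation to strings by $q[\Lambda] = q$ and $q[wb] = (q[w])[b]$, where $\Lambda$ is the empty string and $b$ is a bit.
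All this is defined for every board; we never assume that the cells along a path are different.

\medskip
For each string $w$ of length at most $m$, we define a strict linear order $<_w$ on the cells, by downward induction on the length of~$w$.
\begin{itemize}[leftmargin=*]
  \item If $|w| = m$, then $w$ is a cell. The least element of $<_w$ is $w[w]$. The other cells follow in the usual order of strings.
  \item If $|w| < m$, then $p <_w q$ if the triple $(p[0], p[1], p)$ lexicographically precedes the triple $(q[0], q[1], q)$.
    The first components are compared by $<_{w0}$, the second ones by $<_{w1}$, and the third ones by the usual order of strings.
\end{itemize}
In the second case we obtain a linear order, because different cells have different triples.

\begin{lemma}\label{lem:copy}
  Let $p = b_1 \ldots b_m$ be a cell, and let $p_h = p[b_1 \ldots b_h]$ for $0 \le h \le m$.
  Assume that the cells $u_0, \ldots, u_m$ satisfy $u_m \ne p_m$, and for $1 \le h \le m$,
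  \[
    u_{h-1}[b_h] \;=\; u_h \qquad\text{and}\qquad u_{h-1}[1-b_h] \;=\; p_{h-1}[1-b_h].
  \]
  Then $p <_\Lambda u_0$.
\end{lemma}

\begin{proof}
  We show that $p_h <_{b_1 \ldots b_h} u_h$ by downward induction on~$h$.
  For $h = m$ this holds, because $p_m = p[p]$ is the least element of~$<_p$.
  Assume it holds for some $h \ge 1$, and compare the triples of $p_{h-1}$ and~$u_{h-1}$.
  If $b_h = 0$, their first components are $p_h$ and $u_h$.
  If $b_h = 1$, their first components are the same cell, and their second components are $p_h$ and~$u_h$.
  In both cases, the triple of $p_{h-1}$ comes first.
\end{proof}

\noindent
Next we define the requests that create such cells $u_{m-1}, \ldots, u_0$.
Each of them takes $r$ requests, and hence the whole update takes $N$ requests.

\begin{definition*}
  Let $0 \le i < N$, and let $(q_0, \ldots, q_i)$ be a sequence of cells.
  Write $i = ar + j$ with $0 \le j < r$, and let $h = m-a$.
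  Let $p = q_0$, and use the notations $b_h$ and $p_h$ of Lemma~\ref{lem:copy}. Let
  \[
    u \;=\; \begin{cases} p_m \text{ with its first bit flipped} & \text{if } a = 0, \\ q_{ar} & \text{if } a \ge 1, \end{cases}
    \qquad\qquad v \;=\; p_{h-1}[1-b_h].
  \]
  Let $z_a = u\,v\,0^{rg-2m}$ if $b_h = 0$, and $z_a = v\,u\,0^{rg-2m}$ if $b_h = 1$.
  Cut $z_a$ in blocks $z_{a,0}, \ldots, z_{a,r-1}$ of length~$g$.
  The {\em request} of the sequence is the $n$-bit string
  \[
    R(q_0, \ldots, q_i) \;=\; \begin{cases} q_i\;1\;z_{a,j} & \text{if } i = 0, \\ q_i\;0\;z_{a,j} & \text{if } i \ge 1. \end{cases}
  \]
  For $0 \le i \le N$, a {\em run of length $i$} is a sequence $(q_0, \ldots, q_i)$ with $D(q_{l+1}) = R(q_0, \ldots, q_l)$ for all $0 \le l < i$.
\end{definition*}

\noindent
{\em Remarks.}
\\- The string $z_a$ depends only on $a$, $q_0$ and $q_{ar}$. Thus $r$ consecutive requests of a run use the same~$z_a$.
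\\- Each single cell is a run of length~$0$.
\\- In a run, we have $\prev(q_{l+1}) = q_l$.

\begin{lemma}\label{lem:complete}
  If $(q_0, \ldots, q_N)$ is a run of length $N$, then $q_0 <_\Lambda q_N$.
\end{lemma}

\begin{proof}
  By the remarks, for $0 \le a < m$ we have
  \[
    \rec(q_{(a+1)r}) \;=\; \data(q_{ar+1}) \cdots \data(q_{ar+r}) \;=\; z_{a,0} \cdots z_{a,r-1} \;=\; z_a .
  \]
  Let $p = q_0$, let $u_m$ be $p_m$ with its first bit flipped, and let $u_{m-a} = q_{ar}$ for $1 \le a \le m$.
  For $0 \le a < m$ and $h = m-a$, the cell $u$ in the definition of $z_a$ is $u_h$, and the record of $u_{h-1}$ is~$z_a$.
  Hence $u_{h-1}[b_h] = u_h$ and $u_{h-1}[1-b_h] = p_{h-1}[1-b_h]$.
  Since $u_0 = q_N$, the result follows from Lemma~\ref{lem:copy}.
\end{proof}

\begin{lemma}\label{lem:unique}
  Each cell is the last element of at most one run of positive length.
\end{lemma}

\begin{proof}
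  Let $(q_0, \ldots, q_i)$ be a run with $i \ge 1$ and $q_i = q$. Then $q_{i-l} = \prev^l(q)$ for $0 \le l \le i$.
  The flag of $q_1$ is~$1$, and the flags of $q_2, \ldots, q_i$ are~$0$.
  Hence $i-1$ is the least $l \ge 0$ for which $\flag(\prev^l(q)) = 1$.
  Thus $q$ determines $i$, and therefore the whole run.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
  If a cell $q$ is the last element of a run whose length lies in $\{1, \ldots, N-1\}$, let $\run(q)$ be this run.
  Otherwise, let $\run(q)$ be the run $(q)$ of length~$0$.
  Let $\alpha(q)$ be the first cell of $\run(q)$, and let $\lambda(q)$ be the length of this run. We define
  \[
    \nxt(q) \;=\; R(\run(q)).
  \]
  We let $q \prec q'$ if $(\alpha(q), \lambda(q), q)$ lexicographically precedes $(\alpha(q'), \lambda(q'), q')$,
  where the first components are compared by $<_\Lambda$, and the other ones in the usual way.
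  This is a strict linear order. Item (a) holds by the definition of a request.

  \medskip
  We prove (b). Assume $D(q') = \nxt(q)$. By appending $q'$ to $\run(q)$, we obtain a run of length $\lambda(q)+1 \le N$.
  By Lemma~\ref{lem:unique}, no other run of positive length ends in~$q'$. There are two cases.
  \begin{itemize}[leftmargin=*]
    \item If $\lambda(q) + 1 < N$, then this run is $\run(q')$. Hence $\alpha(q') = \alpha(q)$ and $\lambda(q') = \lambda(q)+1$.
    \item If $\lambda(q) + 1 = N$, then $\run(q') = (q')$. By Lemma~\ref{lem:complete}, we have $\alpha(q) <_\Lambda q' = \alpha(q')$.
  \end{itemize}
  In both cases $q \prec q'$.

  \medskip
  It remains to prove (c). The two children of a cell are found with $r$ inspections.

  First we show how to compare two different cells in the order $<_\Lambda$.
  We maintain a triple $(w,p,q)$ with $p \ne q$, for which we need to decide whether $p <_w q$. Initially $w = \Lambda$.
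  Assume $|w| < m$. If $p[0] \ne q[0]$, we continue with $(w0, p[0], q[0])$.
  Otherwise, if $p[1] \ne q[1]$, we continue with $(w1, p[1], q[1])$.
  If both pairs of children are equal, we compare $p$ and $q$ as strings.
  When $|w| = m$, we compute $w[w]$ and answer directly.
  This takes at most $2mr + mr = 3N$ inspections.

  To compute $\run(q)$, we inspect $q, \prev(q), \prev^2(q), \ldots$ until we see a flag~$1$, but we give up after $N-1$ cells.
  If we see one, then the proof of Lemma~\ref{lem:unique} gives the only candidate $(q_0, \ldots, q_i)$.
  With $N$ inspections, we find the cells $p_h$ and $p_{h-1}[1-b_h]$ for $p = q_0$ and all~$h$.
  Now all requests of the candidate are known, and we check whether it is a run.
  If there is no candidate or the check fails, then $\run(q) = (q)$, and its request is found with $N$ more inspections.
  Hence $\alpha(q)$, $\lambda(q)$ and $\nxt(q)$ are computed with $O(N)$ inspections, and the same bound follows for~$\prec$.

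  For the running time, note that a record has length $rg < 2m+g \le 2n$.
  We write the cells of the candidate and their contents on one tape, and the pairs $(b_h, p_{h-1}[1-b_h])$ on another.
  The check reads each of these lists once, in the reverse order of writing.
  Thus all procedures consist of $O(N)$ operations that copy or compare strings of length $O(n)$ or update a counter, and they take $O(Nn)$ steps.
\end{proof}

\section{Many separating strings, winning strategy}\label{sec:stratH}

In the previous strategy, only the agent that scans the largest cell is sure to succeed.
Now we let the scanned sets overlap, so that almost every agent sees one of the few top cells.
Bob can store the outputs of these agents only in top cells, and there are not enough of them.

We use the expander graphs of Margulis and Gabber--Galil~\cite{GG}, see~\cite[Construction~8.1 and Theorem~8.2]{HLW}.
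For a positive integer $B$, let $V = \mathbb Z_B \times \mathbb Z_B$. Let $\pi_1, \ldots, \pi_8$ be the four permutations that map $(x,y)$ to
\[
  (x+2y,\;y), \qquad (x+2y+1,\;y), \qquad (x,\;y+2x), \qquad (x,\;y+2x+1),
\]
together with their inverses.
In the resulting $8$-regular multigraph, all eigenvalues except the largest have absolute value at most~$5\sqrt 2$.
Let $\theta = 5\sqrt2/8 < 1$, and for $\sigma \in \{1,\ldots,8\}^s$ let $\pi_\sigma = \pi_{\sigma_1} \circ \cdots \circ \pi_{\sigma_s}$.

\begin{lemma}\label{lem:expander}
  Let $X,Y \subseteq V$. If $\pi_\sigma(v) \notin Y$ for all $v \in X$ and $\sigma \in \{1,\ldots,8\}^s$, then $|X| \cdot |Y| \le \theta^{2s}|V|^2$.
\end{lemma}

\begin{proof}
  Let $A$ be the adjacency matrix divided by~$8$.
  Split the indicator vectors of $X$ and $Y$ in a constant part and an orthogonal part. This gives
  $0 = \langle 1_X, A^s 1_Y \rangle \ge |X|\,|Y|/|V| - \theta^s\sqrt{|X|\,|Y|}$.
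\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stratH}]
  We may assume that $\varepsilon$ is a negative power of~$2$.
  Let $\Delta = m-\ell \ge 1$ and $\ell' = 2\lfloor \ell/2 \rfloor$.
  We identify $\bits^{\ell'}$ with the set $V$ for $B = 2^{\ell'/2}$.
  Let $s = c_1\Delta$, where the integer $c_1$ depends only on $\varepsilon$ and is so large that
  \[
    \theta^{2s} \;\le\; \varepsilon^2\, 2^{-\Delta-3}
  \]
  for all $\Delta \ge 1$.
  Let $n' = n - 3s - 1$. If $c \ge 6c_1+3$, then $n'-m-1 \ge (n-m-1)/2$, and hence $n' \ge m+2$ and $N(m,n') \le 2N(m,n)$.
  Let $\prec$ and $\nxt$ be given by Proposition~\ref{prop:order} for the board in which each of Bob's strings is cut to its first $n'$ bits.

  \medskip
  \noindent
  {\em Strategy of agent $w$.}
  Let $v \in V$ consist of the first $\ell'$ bits of~$w$.
  For each $\sigma \in \{1,\ldots,8\}^s$, scan the cells that start with $\pi_\sigma(v)$.
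  Let $q$ be the largest of all scanned cells, and let $\sigma$ be the first sequence for which it was scanned.
  Output $\nxt(q)$, followed by a $3s$-bit code of $\sigma$, followed by the last bit of~$w$.
  {\em End of the strategy.}

  \medskip
  \noindent
  An agent scans at most $8^s\, 2^{\Delta+1} = 2^{O(\Delta)}$ cells, and each $\pi_i$ is computed in linear time.
  Hence for large $c$, the strategy is efficient and respects the bound~$Q$.

  The outputs are pairwise different. Indeed, by item (a), an output determines $q$, and hence $\pi_\sigma(v)$.
  It also contains $\sigma$, so it determines~$v$. Finally, $w$ is determined by $v$ and the last bit.

  It remains to count the outputs that appear on the board.
  Let $S$ be the set of the $\varepsilon|V|/2$ largest cells; this number is a positive integer if $c$ is large.
  Let $Y \subseteq V$ be the set of their $\ell'$-bit prefixes.
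  Since $m - \ell' \le \Delta+1$, we have $|Y| \ge \varepsilon\, 2^{-\Delta-2}|V|$.
  Let $X$ be the set of all $v$ such that $\pi_\sigma(v) \notin Y$ for all~$\sigma$.
  By Lemma~\ref{lem:expander} and the choice of $s$, we have $|X| \le \varepsilon|V|/2$.
  Thus at most $\varepsilon 2^\ell/2$ agents have their prefix $v$ in~$X$.

  Each other agent scans a cell of $S$, and hence its cell $q$ lies in~$S$.
  If a cell $q'$ contains the output of such an agent, then the first $n'$ bits of this content are $\nxt(q)$.
  By item (b) we have $q \prec q'$, and hence $q' \in S$.
  Different outputs need different cells, so this happens for at most $|S| \le \varepsilon 2^\ell/2$ agents.
  In total, at most $\varepsilon 2^\ell$ outputs appear on the board.
\end{proof}

\appendix

\section{Definition of time-bounded complexity}\label{sec:machines}

Logarithms have base~$2$. All machines are deterministic multitape Turing machines.
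A machine receives a program $p$ and a condition $y$ on separate tapes, and numbers are given in binary.
For a machine with advice, $p$ is the advice and $y$ is the input.

We fix a machine $U$ with the following property.
For each machine $M$ there are a string $e$, which we call the {\em prefix} of $M$, and a constant $c_M$ such that for all $p$, $y$ and $T \ge |p|+|y|+2$:
if $M(p,y)$ halts within $T$ steps, then $U(ep,y)$ halts with the same output within $c_M\, T\log T$ steps.
Such machines exist by the simulation of Hennie and Stearns~\cite{HS}, and our results hold for each of them. Let
\[
  \C^t(x \mid y) \;=\; \min \{ |p| : U(p,y) \text{ outputs } x \text{ within } t \text{ steps} \},
\]
where the minimum of the empty set is infinite. If $y$ is empty, we omit it.

The logarithmic slowdown is only used to convert the running time of a machine to that of~$U$.
If $U$ has polynomial slowdown, the same proof gives Theorem~\ref{th:main} with $t' = (2^d t)^c$.

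\end{document}
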